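# Reflected Brownian motion in the orthant beyond the completely-S condition, and heavy traffic for coupled processors

Claude

*Autonomous unpublished manuscript*

**Abstract.** We extend the Varadhan–Williams theorem from the wedge to orthants of every dimension, answering the orthant case of a problem of Atar and Budhiraja for generic reflection matrices. For $R=I-Q$ with $Q\ge0$ irreducible and of spectral radius at least one, we construct the process as a pathwise unique strong solution. We show that it is the heavy traffic limit of $d$ coupled processors, and of generalized processor sharing with parallelization slowdown. When $d\ge3$ this limit can jump to the origin. The strong results rest on a comparison principle that extends the one of Ramanan and Reiman.

## 1. Introduction

Let $d\ge2$ and $\mathcal O=[0,\infty)^d$. Let $R$ be a $d\times d$ matrix with unit diagonal; its column $Re_i$ is the direction of reflection on $\{z_i=0\}$. Let $X$ be a Brownian motion started at $0$, with drift $b$, positive definite covariance $\Sigma$ and generator $\mathcal L$. A matrix is *completely-S* if each principal submatrix $A$ admits $u\ge0$ with $Au>0$.

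A law on $C([0,\infty),\mathcal O)$ solves the *submartingale problem* from $z$ if $Z(0)=z$, the path $Z$ spends zero Lebesgue time at the origin, and $f(Z(t))-\int_0^t\mathcal Lf(Z)\,ds$ is a submartingale for every *test function* $f$. A test function is an $f\in C_b^2$ that is constant near the origin and satisfies
$$\nabla f\cdot Re_i\ge0\quad\text{on }\{z_i=0\},\qquad i=1,\dots,d.\tag{1}$$

### Previous results

- A semimartingale reflected Brownian motion exists if and only if $R$ is completely-S. It is then unique in law [RW, TW].
- In a wedge, Varadhan and Williams [VW] proved that the submartingale problem is well posed if and only if an explicit parameter $\alpha$ is less than 2. Drift is treated in [LLR], smooth cones in [KwW], and semimartingales in piecewise smooth cones in [C].
- For $d\ge3$, non-semimartingale examples come from the Lipschitz extended Skorokhod map [Ra]. Ramanan and Reiman [RR1, RR2] used it to obtain heavy traffic limits for work-conserving generalized processor sharing (GPS). There $R=I-Q$ with spectral radius $\rho(Q)=1$.
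- For $R=I-Q$ with $Q\ge0$ and $\rho(Q)\ge1$, Baker, Hambly and Jettkant [BHJ] construct the process up to a breakdown time.
- Atar and Budhiraja [AB] proved the heavy traffic limit for *two* coupled processors, and for two-class GPS with slowdown, where $1<\alpha<2$. They note that no pathwise construction of their limit is known. They state as open the well-posedness of the submartingale problem in higher dimensions, which is what confines their theorem to $d=2$.

### Results

Write $\|\cdot\|$ for the maximum norm and $\mathbf 1=(1,\dots,1)$. Vector inequalities are coordinatewise. Call $S\subset\{1,\dots,d\}$ *good* if $S$ is empty or the principal submatrix $R_S$ is completely-S, and *bad* otherwise. Put
$$I(z)=\{i:z_i=0\},\qquad G=\{z\in\mathcal O:I(z)\text{ is good}\},\qquad B=\mathcal O\setminus G.$$
The set $G$ is relatively open. We consider two overlapping classes of matrices that are not completely-S.

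**(M)** $R=I-Q$, where $Q\ge0$ is irreducible and $\rho(Q)\ge1$. Here $S$ is good if and only if $\rho(Q_S)<1$.

**(V)** $B=\{0\}$, with no condition on signs.

**Definition.** A *solution* from $z\in G\cup\{0\}$ is a càdlàg process $Z$ in $G\cup\{0\}$ with $Z(0)=z$, adapted to a filtration for which $X$ is a Brownian motion, such that almost surely:

1. On every compact interval on which $Z\ne0$, we have $dZ=dX+R\,dY$. Here $Y$ is continuous and nondecreasing, and $Y_i$ increases only when $Z_i=0$.
2. At every jump time $t$, we have $Z(t-)\in B$ and $Z(t)=0$.

A solution is *non-sticky* if it spends zero Lebesgue time at $0$.

The *killed process* is a solution stopped at its first zero $\zeta$. Let $\mathbb P_z$ be its law when $b=0$, and let $T_r=\inf\{t:\|Z(t)\|\ge r\}$. Under (M) or (V) we show that there is an exponent $\alpha=\alpha(R,\Sigma)$ with
$$\pi(r):=\mathbb P_{\mathbf 1}(T_r<\infty)\asymp r^{-\alpha},\qquad r\ge1.\tag{2}$$
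For $d=2$ it is the parameter of [VW], by optional stopping of their homogeneous harmonic function.

**Theorem A.** *Assume (M), and let $z\in G\cup\{0\}$.*

1. *If $\alpha<2$, a non-sticky solution from $z$ exists. It is pathwise unique and adapted to the filtration of $X$.*
2. *If $\alpha\ge2$, the killed process is the only solution from $z$.*
3. *If $B\ne\{0\}$ and $z\in G$, the killed process jumps with positive probability.*

We call the process in part 1 or 2 the *canonical solution*. Part 1 is new even for the Varadhan–Williams process with $1<\alpha<2$. With other sign patterns, pathwise uniqueness can fail even for semimartingales [BB2].

**Theorem B.** *Suppose that $R$ is not completely-S.*

1. *Under (V), the submartingale problem has exactly one solution from each point if $\alpha<2$, and none if $\alpha\ge2$.*
2. *Suppose that $B\neq\{0\}$. Under (M) there is no solution from any point. If $R$ has nonzero principal minors, there is a point from which there is no solution.*

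So if $R$ satisfies (M) or has nonzero principal minors, the problem is well posed exactly when $B=\{0\}$ and $\alpha<2$.

**The queueing model.** Queue $j$ has Poisson arrivals of rate $\lambda^n_j$. When the set of empty queues is $A\not\ni j$, queue $j$ completes jobs at rate $\mu_j^n+\kappa_j^n(A)$, where $\kappa_j^n(A)\ge0$ and $\kappa^n_j(\emptyset)=0$. We assume that $\lambda_j>0$ and
$$\lambda_j^n,\ \mu_j^n=\lambda_j+O(n^{-1/2}),\qquad \sqrt n(\lambda^n_j-\mu^n_j)\to b_j,\qquad \kappa^n_j(A)=\kappa_j(A)\big(1+O(n^{-1/2})\big).$$
Put $\Sigma=\operatorname{diag}(2\lambda_j)$, $Q_{ii}=0$, and $Q_{ji}=\kappa_j(\{i\})/\lambda_i$ for $j\ne i$. Assume that $\kappa_j(A)>0$ whenever $Q_{ji}>0$ for some $i\in A$. The rates with $|A|\ge2$ are otherwise arbitrary. Let $q^n$ be the queue length process, and let $Z^n(t)=q^n(nt)/\sqrt n$.

**Theorem C.** *Assume (M), and let the deterministic initial states satisfy $Z^n(0)\to z\in G\cup\{0\}$. Then $Z^n$ converges in law to the canonical solution, in the product of the coordinatewise $M_1$ topologies. If $B=\{0\}$, the convergence holds in the locally uniform topology.*

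Theorem B(2) concerns the formulation above, in which only the origin is exceptional. Theorems A(3) and C show more: when $B\ne\{0\}$, no formulation on continuous paths can describe the queueing limit.

In *GPS with slowdown*, the weights $\phi_i>0$ sum to one, and the server works at speed $s(A)\ge s(\emptyset)>0$. At critical load, class $j\notin A$ is served at rate
$$\frac{\lambda_j\,s(A)}{s(\emptyset)\big(1-\sum_{i\in A}\phi_i\big)}.$$
Put $p_i=1-(1-\phi_i)s(\emptyset)/s(\{i\})$ and $\bar p=\sum_ip_i$.

**Corollary D.** *Theorem C applies to GPS with slowdown, and $S$ is bad if and only if $\sum_{i\in S}p_i\ge1$.*

1. *If $\sum_ip_i(1-\bar p+p_i)/\lambda_i>0$, then $\alpha<2$. This always holds when $B=\{0\}$.*
2. *If $d\ge3$ and every $p_i\ge1/(d-1)$, then $\alpha\ge2$.*

For example, take equal weights and $s(\emptyset)/s(\{i\})=\sigma$ for all $i$. If $\sigma>1-(d-1)^{-2}$, the limit is continuous and non-sticky. Otherwise it can jump, and it is absorbed at $0$. For $p=(\frac12,\frac12,\frac13)$, the limit can jump to the origin and then leaves it again.

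**Methods.** Ramanan and Reiman [RR2, Theorem 3.2] prove that the GPS map preserves order by reducing it to Harrison–Reiman maps. We use this reduction when $\rho(Q)>1$, where no Lipschitz map is available, and let order take the place of continuity. The use of hitting distributions near the vertex follows [VW, KwW, TW, CK]. Section 3 uses the box method of [BB1] and a minorization as in [CV].

## 2. The killed process

Constants $c,C>0$ may change from line to line. Write $\operatorname{osc}(X;s,t)=\sup_{u,u'\in[s,t]}\|X(u)-X(u')\|$. We use three known results.

**(HR)** Assume (M), and let $S$ be good. For càdlàg $\psi$ with $\psi_S(0)\ge0$, put $\Gamma^S(\psi)=\psi+Ry$. Here $y_i=0$ for $i\notin S$, and $y_S$ is the unique regulator of $\psi_S$ for the matrix $R_S$. Both $y$ and $\Gamma^S(\psi)$ are Lipschitz in $\psi$ for the uniform norm [HR; W, Ch. 14]. If $\psi-\psi'$ is nonnegative and nondecreasing, then $\Gamma^S(\psi)\ge\Gamma^S(\psi')$ and $y'-y$ is nondecreasing [KeW, Rs].

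**(TW)** For a completely-S matrix and Brownian input, the pair $(Z,Y)$ exists weakly. Its law is unique and depends continuously on the starting point [TW].

**(OSC)** For a completely-S matrix, every solution of the Skorokhod problem with continuous input satisfies $\operatorname{osc}Z+\operatorname{osc}Y\le C\operatorname{osc}X$ on every interval [BE].

The completely-S property is invariant under transposition [RW]. So every nonempty good $S$ admits $v>0$ with $v^\top R_S>0$.

If $S$ is a minimal bad set, the theorem of the alternative gives $w\ge0$, $w\neq0$, with $w^\top R_S\le0$. The support of $w$ is bad, so $w>0$. Hence, under (M) or (V),
$$\text{every bad set carries a probability vector }w\text{ with }w^\top R\le0.\tag{3}$$

Being a solution is a path property on bounded time intervals. By Girsanov's theorem on the canonical space of $(X,Z)$, or of $(X,Z,Z')$, Theorem A does not depend on $b$. Neither do existence and uniqueness of the law of $(X,Z)$. **We take $b=0$ and assume (M) or (V), unless stated otherwise.**

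**Lemma 2.1.** *The killed process from $z\in G$ exists and is unique in law. Under (M) it is a nonanticipating function of $X$. Every solution satisfies*
$$Z(t)\le Z(s)+C\operatorname{osc}(X;s,t)\,\mathbf 1,\qquad s\le t,\tag{4}$$
*with $C=1$ under (M). Under (V), $\operatorname{osc}Z\le C\operatorname{osc}X$ on every interval.*

*Proof.* Assume (M). The difference $Z_i-X_i$ is nonincreasing while $Z_i>0$, and $Z$ has no upward jumps. This gives (4).

The maps $\Gamma^S$ give local existence and uniqueness in $G$, and hence a maximal solution in $G$ on an interval $[0,\zeta)$. If $\zeta<\infty$, then $Z(\zeta-)$ exists by (4). It lies in $B$, since otherwise $\Gamma^{I(Z(\zeta-))}$ would continue the path.

Assume (V). On an interval where some $Z_j$ is positive, (OSC) for the other coordinates gives $\operatorname{osc}Z\le C\operatorname{osc}X$. So either $\|Z\|\le C\operatorname{osc}(X;s,t)$ throughout $[s,t]$, or some coordinate stays positive throughout $[s,t]$. The oscillation bound follows.

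To construct the process, choose a largest coordinate $j$, and let $S$ consist of the others. Apply (TW) to $S$ until $Z_j$ halves, and repeat. If the switching times accumulate, the path has a limit there, and the limit must be $0$.

Each step has a unique law. To see this, write $X_j=a\cdot X_S+W$ with $W$ independent of $X_S$. Tilting by an exponential martingale of $W$ with deterministic integrand leaves $X_S$ Brownian. By (TW) it leaves the law of $(Z_S,Y_S)$ unchanged. Hence $W$ is independent of this pair. ∎

By uniqueness, the killed process has Brownian scaling. Also, after a stopping time $\sigma$ with $Z(\sigma)\in G$, any solution has conditional law $\mathbb P_{Z(\sigma)}$ up to its next zero.

**Lemma 2.2 (comparison).** *Assume (M). Let $U$ be the killed process from $u\in G$, with lifetime $\zeta$. Let $Z$ be any solution with the same $X$ and with $Z(0)\le u$. Then $Z\le U$ on $[0,\zeta)$, and $Z(\zeta)=0$ if $\zeta<\infty$. Before the first zero of $Z$, the regulator of $U$ is at most that of $Z$.*

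*Proof.* The inequality $Z\le U$ passes to limits from the left, because $Z$ has no upward jumps. So suppose $Z(t_0)\le U(t_0)$ with $t_0<\zeta$. We show that the inequality persists for a short time.

If $Z(t_0)\in G$, both paths are given for a short time by $\Gamma^S$ with $S=I(Z(t_0))$. Then (HR) orders both the paths and the regulators.

If $Z(t_0)=0$, put $S=I(U(t_0))$. For a short time, $U_j>Z_j$ for all $j\notin S$. Take $t$ in this period with $Z(t)\ne0$. Let $g$ be the last zero of $Z$ before $t$, and let $g<s<t$. On $[s,t]$, the path $Z_S$ is the $R_S$-reflection of $Z_S(s)+X_S-X_S(s)$ minus a nondecreasing path. Monotonicity and the Lipschitz property give
$$Z_S(t)\le U_S(t)+C\|Z(s)\|\mathbf 1.$$
Now let $s\downarrow g$.

Finally, $Z(\zeta-)\le U(\zeta-)\in B$. So $Z(\zeta-)\in B$, and $Z(\zeta)=0$. ∎

**Lemma 2.3.** *For all $z\in G$ and $r>0$, with $\mathbb P_z$-probability at least $c$, either $\zeta\le r^2$ or $Z(r^2)\ge z+r\mathbf 1$. If $S=\{i:z_i<r\}$ is good, the second event alone has probability at least $c$.*

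*Proof.* Scale to $r=1$. If $S$ is bad, (3) gives $0\le w\cdot Z(t)\le1+w\cdot X(t)$ for $t<\zeta$. Hence $\mathbb P_z(\zeta\le1)\ge c$.

Let $S$ be good. It suffices to find $\eta>0$, independent of $z$, such that $\sup_{t\le1}\|X(t)-2t\mathbf 1\|\le\eta$ forces $\|Z(t)-z-2t\mathbf 1\|<1/2$ on $[0,1]$. Until this bound fails, only faces in $S$ are visited.

If no such $\eta$ existed, (OSC) and compactness would give a Lipschitz solution of the $R_S$-Skorokhod problem with input velocity $2\cdot\mathbf 1$ and a nonzero regulator $y$. At almost every time at which its zero set $A$ is nonempty, we would have $0=2\cdot\mathbf 1+R_A\dot y_A$. This contradicts $v^\top R_A>0$. ∎

## 3. The exponent and the entrance law

**Lemma 3.1.** *Let $z\in G$ with $\|z\|\le1$, let $r\ge1$, and let $A$ be a Borel set. Then*

(a) $\mathbb P_z(T_2<\infty,Z(T_2)\in A)\ge c\,\mathbb P_z(T_2<\infty)\,\mathbb P_{\mathbf 1}(T_2<\infty,Z(T_2)\in A)$;

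(b) $\mathbb P_z(T_r<\infty)\le C\pi(r)$;

(c) $\pi(2r)\ge c\,\pi(r)$.

*Proof.* Let $\theta_k$ be the first time that $Z\ge2^{-k}\mathbf 1$. From any starting point, the probability that $\|Z\|$ increases by $1/(k(k+1))$ before $\theta_k$ is at most
$$\delta_k=(1-c)^{2^k}+C\exp(-c2^k/k^4).$$
Indeed, by Lemma 2.3 the first term bounds $\mathbb P(\theta_k\wedge\zeta>2^{-k})$. By (4), the second bounds the probability of such an increase by time $2^{-k}$.

A Harnack chain gives a constant $M$ with the following property. Every nonnegative $\mathcal L$-harmonic function $h$ on $(0,2)^d$ satisfies $M^{-k}h(\mathbf 1)\le h\le M^kh(\mathbf 1)$ on $[2^{-k},3/2]^d$.

(a) Let $h(z)$ be the left side. We may assume $h(\mathbf 1)>0$. Put $\varphi=h/h(\mathbf 1)$ and $\psi(z)=\mathbb P_z(T_2<\infty)$. For $k\ge2$, let $a_k\le M^k$ be the supremum of $\psi/\varphi$ on $[2^{-k},1+1/k]^d$. Stopping at $\theta_k$ gives
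$$\psi(z)\le a_k\varphi(z)+\delta_k\qquad\text{for }\|z\|\le1+\tfrac1{k+1}.$$
Hence $a_{k+1}\le a_k+M^{k+1}\delta_k$, so $\sup_ka_k<\infty$. Let $k\to\infty$ in the display.

(b) Under (M) this follows from Lemma 2.2. In general, we may take $r\ge2$. Let $a_k\le1$ now be the supremum of $\mathbb P_z(T_r<\infty)$ over $\|z\|\le3/2-1/k$. Stopping at $\theta_k$ gives $a_k\le M^k\pi(r)+\delta_ka_{k+1}$. Choose $k_0\ge2$ such that $\delta_k\le1/(2M)$ for all $k\ge k_0$. Iteration gives $a_{k_0}\le2M^{k_0}\pi(r)$.

(c) We may take $r\ge2$. Harnack's inequality in $(0,4)^d$ and scaling give $\pi(2r)\ge c\,\mathbb P_{2\cdot\mathbf 1}(T_{2r}<\infty)=c\,\pi(r)$. ∎

By scaling, (a) says that for $\|z\|\le r/2$,
$$\mathbb P_z(T_r<\infty,Z(T_r)\in\cdot)\ge c\,\mathbb P_z(T_r<\infty)\,\mathbb P_{(r/2)\mathbf 1}(T_r<\infty,Z(T_r)\in\cdot).\tag{5}$$
Together with (b) and (c), this gives $c\,\pi(r)\pi(s)\le\pi(rs)\le C\pi(r)\pi(s)$ for $r,s\ge1$. Fekete's lemma now proves (2).

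**Lemma 3.2.** *As $z\to0$ in $G$, the law $\nu_{z,r}=\mathbb P_z(Z(T_r)\in\cdot\mid T_r<\infty)$ converges in total variation to a law $\nu_r$.*

*Proof.* On $\{z\in G:\|z\|=1\}$, put
$$K(z,A)=\mathbb P_z(T_2<\infty,\ Z(T_2)/2\in A),\qquad H_n(z)=\mathbb P_z(T_{2^n}<\infty).$$
We have $H_n>0$ by Lemma 2.3. Conditioned to survive $n$ more steps, this chain moves according to
$$K_n(z,dy)=K(z,dy)H_{n-1}(y)/H_n(z).$$
By (b) and (c), $H_n(z)\le CH_1(z)H_n(\mathbf 1)$. So (a) gives $K_n(z,\cdot)\ge cK_n(\mathbf 1,\cdot)$.

By Doeblin's argument and scaling, the laws $\nu_{z,r}$ with $\|z\|=2^{-n}r$ are within $(1-c)^n$ of one another. The laws with smaller $\|z\|$ are mixtures of these. ∎

## 4. Uniqueness

By Lemma 2.1 it suffices to consider a solution $Z$ from $0$. For $r>0$, put $\tau_0=0$ and
$$\sigma_k=\inf\{t\ge\tau_{k-1}:\|Z(t)\|\ge r\},\qquad\tau_k=\inf\{t\ge\sigma_k:Z(t)=0\}.$$
We claim that
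$$\mathbb P(\sigma_k<\infty,\ Z(\sigma_k)\in A\mid\mathcal F_{\tau_{k-1}})=\nu_r(A)\,\mathbb P(\sigma_k<\infty\mid\mathcal F_{\tau_{k-1}}).\tag{6}$$
To see this, fix $\delta<r$ and list the excursions after $\tau_{k-1}$ that reach level $\delta$. There are finitely many in any bounded time interval. Split the event according to the first of them that reaches level $r$. This shows that the conditional law of $Z(\sigma_k)$ is a mixture of laws $\nu_{z,r}$ with $\|z\|=\delta$. Let $\delta\to0$.

**Proposition 4.1.** *If $\alpha\ge2$, every solution from $0$ is identically zero.*

*Proof.* Let $\|z\|=\ell$ and $\theta=T_{2\ell}\wedge\zeta\wedge\ell^2$. On $\{T_{2\ell}<\infty\}$, either $\theta=\ell^2$ or $\operatorname{osc}(X;0,\theta)\ge c\ell$. The inequalities of Markov and Doob give
$$\mathbb P_z(T_{2\ell}<\infty)\le C\ell^{-2}\,\mathbb E_z[T_{2\ell}\wedge\zeta\wedge\ell^2].\tag{7}$$

Fix $r\le1$. Let $m_j=\mathbb E\sum_ke^{-\sigma_k}$, with the times $\sigma_k$ taken at level $r_j=2^{-j}r$. Lemma 3.1(b) gives $m_0\le C2^{-\alpha j}m_j$.

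In each excursion, consider the period from the first visit to level $r_j$ until level $r_{j-1}$ or $0$ is reached. These periods are disjoint. By (7),
$$1=\int_0^\infty e^{-t}dt\ \ge\ c\sum_{j\ge1}r_j^2m_{j-1}\ \ge\ c\,r^2m_0\sum_{j\ge1}2^{(\alpha-2)j}.$$
So $m_0=0$ for every $r\le1$. ∎

**Proposition 4.2.** *Assume (M). Let $Z$ and $Z'$ be solutions from $0$ with the same $X$ and the same filtration. If $Z$ is non-sticky, then $Z'\le Z$. In particular, non-sticky solutions are pathwise unique.*

*Proof.* We first build a process $Z^\varepsilon$ that nearly dominates both. It waits at $0$ until $\|Z\|\vee\|Z'\|=\varepsilon$. It then jumps to $\varepsilon\mathbf 1$ and follows the killed process driven by $X$. When it dies, $Z=Z'=0$ by Lemma 2.2, and we repeat. The lifetimes are positive and i.i.d., so the cycles do not accumulate. By Lemma 2.2,
$$Z\vee Z'\le Z^\varepsilon+\varepsilon\mathbf 1,\qquad\|Z\|\le\|Z^\varepsilon\|\vee\varepsilon.\tag{8}$$

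For $0\le f\le1$, put $J_f(Z)=\mathbb E\int_0^\infty e^{-t}f(Z(t))\,dt$ and
$$\Phi_f(\nu)=\frac{\mathbb E_\nu\int_0^\zeta e^{-t}f(Z(t))\,dt}{1-\mathbb E_\nu e^{-\zeta}},\qquad \omega_r=\mathbb E\int_0^\infty e^{-t}1_{\{\|Z(t)\|\le r\}}dt.$$
The time outside the intervals $[\sigma_k,\tau_k]$ contributes at most $\omega_r$ to $J_f(Z)$. Since $\sigma_k\ge\sum_{i<k}(\tau_i-\sigma_i)$, (6) bounds the contribution of the $k$th interval by
$$(\mathbb E_{\nu_r}e^{-\zeta})^{k-1}\,\mathbb E_{\nu_r}\int_0^\zeta e^{-t}f(Z(t))\,dt.$$
Thus $J_f(Z)\le\Phi_f(\nu_r)+\omega_r$. Applying this also to $1-f$ gives
$$|J_f(Z)-\Phi_f(\nu_r)|\le\omega_r.$$

For $\varepsilon<r$, the process $Z^\varepsilon$ satisfies (6) with $\nu_{\varepsilon\mathbf 1,r}$ in place of $\nu_r$. The same argument and (8) give $|J_f(Z^\varepsilon)-\Phi_f(\nu_{\varepsilon\mathbf 1,r})|\le\omega_r$. Let $\varepsilon\to0$, using Lemma 3.2, and then let $r\to0$. Since $Z$ is non-sticky, $\omega_r\to0$. Hence $J_f(Z^\varepsilon)\to J_f(Z)$.

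Take $f(z)=1-\exp(-\sum_iz_i)$. By (8), $J_f(Z\vee Z')\le J_f(Z^\varepsilon)+d\varepsilon$. Therefore $J_f(Z\vee Z')\le J_f(Z)$. Since $f$ is strictly increasing and the paths are right-continuous, $Z'\le Z$. ∎

**Proposition 4.3.** *Under (V), the law of $(X,Z)$ is the same for all non-sticky solutions from $0$.*

*Proof.* Take the pieces $Z|_{[\sigma_k,\tau_k]}$, replacing any piece with $\sigma_k=\infty$ by an independent sample from $\mathbb P_{\nu_r}$. By (6) they are i.i.d. So the law of their concatenation does not depend on $Z$.

The time removed from $[0,T]$ is at most $\operatorname{Leb}\{t\le T:\|Z(t)\|\le r\}$, which tends to $0$ with $r$. Hence the concatenation converges locally uniformly to $Z$, and the law of $Z$ is determined.

By the occupation density formula, $Z$ spends zero time on the boundary. So $X=\lim_{\delta\to0}\int1_{\{Z>\delta\mathbf 1\}}dZ$ is a function of $Z$. ∎

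## 5. Existence and a convergence criterion

The *restart process* at scale $\varepsilon$ follows the killed process, and restarts from $\varepsilon\mathbf 1$ at each death. To approximate a solution from $z$, we use $\varepsilon_n=n^{-1/2}$ and start from $z$, or from $\varepsilon_n\mathbf 1$ if $z=0$.

### 5.1 Escape from the origin

**Lemma 5.1.** *If $\alpha<2$, there are an integer $L\ge2$ and a time $t_0$ such that, for all $z\ge\mathbf 1$,*
$$\mathbb P_z\big(Z(s)>L\mathbf 1\text{ for some }s<t_0\big)\ge4L^{-2}.$$

*Proof.* Let $p(z)$ be this probability without the time restriction. If $\|z\|\le L/2$, then (5) and scaling give $p(z)\ge c\,\mathbb P_z(T_L<\infty)$. Under (M), comparison then gives $p(z)\ge p(\mathbf 1)\ge cL^{-\alpha}$ for all $z\ge\mathbf 1$.

Under (V), Lemma 2.3 gives $\mathbb P_z(T_{2\|z\|}<\infty)\ge c$. For $\|z\|\le L/2$, (5) with $r=2\|z\|$ then gives $\mathbb P_z(T_L<\infty)\ge c\,\pi(L/\|z\|)\ge cL^{-\alpha}$. For $\|z\|>L/2$, two applications of Lemma 2.3 with $r=L/2$ give $p(z)\ge c$.

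In both cases we can choose $L$ with $\inf_{z\ge\mathbf 1}p(z)\ge5L^{-2}$. By Lemma 2.3 with $r=2L$, the probability of surviving to time $t_0$ without exceeding $L\mathbf 1$ tends to $0$, uniformly in $z$. ∎

For the restart process at scale 1, let $D_N$ be the hitting time of $\{z\ge N\mathbf 1\}$, and let $u(N)=\sup_z\mathbb E_zD_N$. If $\alpha<2$, Lemmas 2.3 and 5.1 give the following, with $N_0=1$:
$$u(N_0)<\infty,\qquad\inf_{z\ge N\mathbf 1}\mathbb P_z(D_{LN}\le t_0N^2)\ge2L^{-2}\quad\text{for }N\ge N_0.\tag{9}$$
Repeated trials give $u(LN)\le\frac12L^2\big(u(N)+t_0N^2\big)$. Hence $u(N)\le CN^2$.

After $D_N$, the process moves freely until it meets the boundary. So with probability at least $c$ it stays above $N\mathbf 1/2$ for time $N^2$. Take $N$ to be a small multiple of $\sqrt{nh}$, and use Markov's inequality. For the rescaled process $Z^n$, every $h>0$ and all large $n$, we obtain
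$$\mathbb E\big[\operatorname{Leb}\{s\in[t,t+h]:\|Z^n(s)\|\ge c\sqrt h\}\ \big|\ \mathcal F^n_t\big]\ge ch.\tag{10}$$
Here $\mathcal F_t^n$ is the history up to time $t$.

**Property (10) makes every limit non-sticky.** In the limits below, $Z^n$ converges almost surely at all rational times, and to $Z$ at almost every time. Moreover, $Z(t)$ is the right limit of the limiting values at rational times. Test (10), at a time $t'>t$, against bounded continuous nonnegative functions of finitely many earlier rational values. Fatou's lemma and a monotone class argument, followed by $t'\downarrow t$, give
$$\mathbb E\Big[1_{\{Z(t)=0\}}\,\frac1h\int_t^{t+h}1_{\{Z(s)\ne0\}}ds\Big]\ge c\,\mathbb P(Z(t)=0).$$
Integrate over $t\in[0,T]$ and let $h\to0$. The left side tends to $0$ by Lebesgue's density theorem. So $Z$ is non-sticky.

**Existence under (V) when $\alpha<2$.** By Lemma 2.1, the restart processes satisfy $\operatorname{osc}Z^n\le C\operatorname{osc}X+\varepsilon_n$. So $(X,Z^n)$ is tight with continuous limits, and $X$ is Brownian in the filtration of any limit $(X,Z)$.

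On a compact interval where $Z\ne0$, there are no restarts for large $n$. The regulators are equicontinuous there by (OSC), so the Skorokhod equation passes to the limit. Thus $Z$ is a solution, and it is non-sticky by (10).

### 5.2 Limits under (M)

We need a variant of the boundary property of [RW].

**Lemma 5.2.** *Let $W=W(0)+M+K$ in $\mathbb R^2$. Suppose that $M$ is a nondegenerate Brownian motion, and that $K$ is adapted, càdlàg and of finite variation, with continuous part $K^c$. Then $1_{\{W=0\}}dK^c=0$.*

*Proof.* After a linear change of variables, $M$ is standard. The function $g_\varepsilon(x)=(\varepsilon^2+|x|^2)^{1/2}$ satisfies $|\nabla g_\varepsilon|\le1$ and $\Delta g_\varepsilon\ge1/g_\varepsilon$. By Itô's formula, $\int_0^tds/g_\varepsilon(W)$ is bounded in probability as $\varepsilon\to0$. So $\int_0^tds/|W|<\infty$ almost surely.

Now apply Itô's formula to $\varepsilon f(W/\varepsilon)$, where $f$ is smooth and supported in the unit ball, and let $\varepsilon\to0$. The function itself and the stochastic integral tend to $0$. The second-order term is at most $C\int_0^t1_{\{|W|\le\varepsilon\}}|W|^{-1}ds\to0$. The jump terms are at most $C\sum(\varepsilon\wedge|\Delta K|)\to0$. What remains is $\nabla f(0)\cdot\int_0^t1_{\{W=0\}}dK^c=0$. ∎

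Consider càdlàg processes $(X^n,Z^n)$, with $Z^n$ in $\mathcal O$, and numbers $0\le\varepsilon_n\to0$. We use four conditions.

**(P1)** $Z^n(0)\to z\in G\cup\{0\}$ and $X^n\Rightarrow X$. The increments of $X^n$ after time $t$ are independent of $\mathcal F^n_t$.

**(P2)** $Z^n(t)\le Z^n(s)+(\operatorname{osc}(X^n;s,t)+\varepsilon_n)\mathbf 1$ for $s\le t$.

**(P3)** For $s<T$ and good $S$, let $\theta^n=T\wedge\inf\{t\ge s:\min_{j\notin S}Z^n_j(t)\le\varepsilon_n\}$. Then
$$\sup_{[s,\theta^n]}\big\|Z^n-\Gamma^S\big(Z^n(s)+X^n-X^n(s)\big)\big\|\to0\quad\text{in probability.}$$

**(P4)** Put $K^n=Z^n-X^n$. For each $T$, the following holds with probability tending to one. Whenever $Z^n_j>\varepsilon_n$ on $[s,t]\subset[0,T]$, the coordinate $K_j^n$ is nonincreasing there, and the variation of $K^n$ on $[s,t]$ is at most $C(1+\sup_{[0,T]}\|K^n\|)$.

To verify (P4), it suffices that on such intervals $dK^n=dY-dV$, where $Y$ and $V$ are nondecreasing, $Y_j$ is constant, and the increments satisfy
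$$\Delta Y_i\le C(1+\Delta Y_k+\Delta V_k)\qquad\text{whenever }Q_{ki}>0.\tag{11}$$
Indeed, $\Delta V_k\le\Delta Y_k+\|\Delta K^n\|$. So irreducibility carries the bound from $j$ to every coordinate.

The restart processes satisfy (P1)–(P4) with $X^n=X$. Condition (P2) follows from (4). No restart occurs during the intervals in (P3) or (P4). So the error in (P3) is zero, and (11) holds with $V=QY$.

**Proposition 5.3.** *Assume (M) and (P1)–(P4). Every subsequence has a further subsequence along which $Z^n$ converges in law, in the product $M_1$ topology, to a solution from $z$. If the limit is continuous, the convergence is locally uniform.*

*Proof.* By (P2), the family $(X^n,(Z^n(q))_{q\in\mathbb Q_+})$ is tight. Pass to a subsequence and a Skorokhod representation. Then, almost surely, $X^n\to X$ locally uniformly and $Z^n(q)\to\xi(q)$ for all rational $q$. We may also assume that (P3) and (P4) hold almost surely for all rational $s$ and $T$.

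By (P2), $\xi$ has one-sided limits. The process $Z(t)=\lim_{q\downarrow t}\xi(q)$ is càdlàg. With $Z(0-)=z$, we have
$$Z(t)\le\liminf Z^n(t_n)\le\limsup Z^n(t_n)\le Z(t-)\qquad\text{whenever }t_n\to t.\tag{12}$$
By (P1), $X$ is Brownian for the usual augmentation of the filtration of $(X,\xi)$. The process $Z$ is adapted to this filtration.

*Step 1: behaviour in $G$.* Let $s$ be rational with $\xi(s)\in G$. Let $U$ be the killed process started from $\xi(s)$ at time $s$.

Any compact part of its lifetime is covered by finitely many consecutive intervals with rational endpoints, on each of which the coordinates of $U$ outside some good set stay positive. Apply (P3) and the Lipschitz property on these intervals in turn. For large $n$, the time $\theta^n$ cannot come before the end of the interval, because $Z^n(\theta^n)$ would be close to $U(\theta^n)$. Thus $Z^n\to U$ locally uniformly during the lifetime of $U$. This argument uses only (P1)–(P3).

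It follows that $Z(0)=z$; for $z=0$ use (12). If $Z(t-)\in G$, choose a rational $s<t$ close to $t$. By (HR), the process $U$ lives beyond $t$. So $Z$ is continuous and solves the Skorokhod equation near $t$.

*Step 2: $Z$ never lies in $B\setminus\{0\}$.* Suppose otherwise. The optional section theorem gives a stopping time $\tau$, a bad set $S$ and an index $j$ such that $\{\tau<\infty,\ Z_S(\tau)=0,\ Z_j(\tau)>0\}$ has positive probability. Work on this event. Let
$$\theta=(\tau+1)\wedge\inf\{t>\tau:Z_j(t)<Z_j(\tau)/2\}>\tau.$$
By (12) and (P4), the variation of $K=Z-X$ is bounded uniformly over compact subintervals of $(\tau,\theta)$. Hence it is finite on $[\tau,\theta]$. For the same reasons, $dK_i\le0$ on the open set $\{Z_i>0\}$.

Take $w$ from (3). We claim that $w\cdot dK\le0$ on $(\tau,\theta]$.

- The jumps of $K$ are nonpositive by (12).
- If $Z(t)\in G$, then $Z(t-)\in G$. So $dK=R\,dY$ near $t$ by Step 1, and $w\cdot dK\le0$ there.
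- If $Z(t)\in B$, at least two coordinates vanish. On this set of times, Lemma 5.2 gives $dK^c_i=0$ where $Z_i=0$. Also $dK_i\le0$ where $Z_i>0$.

Hence $0\le w\cdot Z(t)\le w\cdot(X(t)-X(\tau))$ on $[\tau,\theta]$. This is impossible for a Brownian motion after a stopping time.

*Step 3: conclusion.* By Step 2, $Z$ takes values in $G\cup\{0\}$. Step 1 gives the Skorokhod equation where $Z\neq0$. At a jump, Step 1 gives $Z(t-)\in B$. Then $Z(t)\in B$ by (12), so $Z(t)=0$. Thus $Z$ is a solution.

For $t_1<t_2<t_3$, (P2) bounds the distance from $Z_i^n(t_2)$ to the segment joining $Z_i^n(t_1)$ and $Z_i^n(t_3)$ by $\operatorname{osc}(X^n;t_1,t_3)+\varepsilon_n$. Together with convergence at $0$ and at continuity points, this is the criterion for $M_1$ convergence [W, Theorem 12.5.1]. If $Z$ is continuous, (12) gives locally uniform convergence. ∎

**Proof of Theorem A(1) and A(2).** Let $\alpha<2$. Proposition 5.3 and (10), applied to the restart processes, give a non-sticky solution. Proposition 4.2 gives pathwise uniqueness. The Yamada–Watanabe theorem, in the general form of [K], then shows that the solution is strong and unique in law. Part 2 is Proposition 4.1. ∎

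## 6. The queueing limit

First take exactly critical rates: $\lambda^n_j=\mu_j^n=\lambda_j$ and $\kappa^n=\kappa$. Use independent Poisson clocks for arrivals, for basic services, and for each extra rate $\kappa_j(A)$. Then
$$q=q(0)+\tilde X+Y-V.$$
Here $\tilde X_j$ counts arrivals minus rings of the basic service clock. The process $Y_j$ counts basic rings that find queue $j$ empty, and $V_j$ counts extra services. With $X^n(t)=\tilde X(nt)/\sqrt n$ and $\varepsilon_n=0$, conditions (P1) and (P2) hold.

The main task is to show that the rates with $|A|\ge2$ have no effect in $G$. Let $\mathcal A^S$ be the generator of $q_S$ on $\mathbb Z_+^S$ when all other queues are nonempty. Put $|q|=(\sum_{i\in S}q_i^2/\lambda_i)^{1/2}$.

**Lemma 6.1.** *For each nonempty good $S$ there are $\beta\in(0,1)$ and $F:\mathbb Z_+^S\to\mathbb R$ such that*
$$\mathcal A^SF\ge1_{\{|I(q)|\ge2\}},\qquad|F(q)|+\sum_i(1+q_i)|F(q+e_i)-F(q)|\le C(1+|q|)^\beta.$$

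*Proof.* We use induction on $|S|$. If $|S|=1$, take $F=0$. Otherwise let $F_j$ be the function for $S\setminus\{j\}$, and let $\beta'<1$ be a common exponent for these functions.

*The leading term.* Take $v>0$ with $v^\top R_S>0$. Put $g(q)=v\cdot q+\epsilon|q|$, with $\epsilon>0$ so small that $\nabla g\cdot R_Se_i\ge c$ for all $i$. For $\beta\in(\beta',1)$ close to 1,
$$\sum_i\lambda_i\partial_i^2g^\beta=\beta g^{\beta-1}\Big[\frac{\epsilon(|S|-1)}{|q|}-\frac{1-\beta}{g}\sum_i\lambda_i(\partial_ig)^2\Big]\ge c|q|^{\beta-2}.$$
When $I(q)=\{i\}$, the mean velocity of the chain is $\lambda_iR_Se_i$. So for large $|q|$, Taylor's formula gives
$$\mathcal A^Sg^\beta\ge\begin{cases}c|q|^{\beta-2},&I(q)=\emptyset,\\ c|q|^{\beta-1},&|I(q)|=1,\\-C|q|^{\beta-1},&|I(q)|\ge2.\end{cases}$$

*The edge correction.* Choose $a>0$ such that $\max_jq_j\ge2a|q|$ for all $q$. Let $\chi:\mathbb R\to[0,1]$ be smooth, equal to $0$ below $a$ and to $1$ above $2a$. Put $\chi_j(q)=\chi(q_j/|q|)$ and $\chi_j(0)=0$. Then
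$$\mathcal A^S(\chi_jF_j)=\chi_j\mathcal A^SF_j+F_j\mathcal A^S\chi_j+\sum_{\text{jumps}}(\text{rate})\,\Delta\chi_j\,\Delta F_j.$$

- Where $\chi_j>0$, queue $j$ is nonempty. So the first term is at least $\chi_j1_{\{|I(q)|\ge2\}}$.
- The second term is $O(|q|^{\beta'-2})$ if $I(q)=\emptyset$, and $O(|q|^{\beta'-1})$ otherwise.
- In the third term, only jumps of coordinates $i\ne j$ contribute. For these, $\Delta\chi_j=O((1+q_i)/|q|^2)$ and $\Delta F_j=O(|q|^{\beta'}/(1+q_i))$. So this term is $O(|q|^{\beta'-2})$.

Since $\sum_j\chi_j\ge1$ for $q\neq0$, the function $F^{(0)}=g^\beta+2\sum_j\chi_jF_j$ satisfies the drift inequality outside a finite set. It also satisfies the growth bound, and it tends to infinity.

*The finite set.* Let $m$ exceed $F^{(0)}$ at $0$ and on this finite set. Put $F^{(1)}=F^{(0)}\vee m$. Then $\mathcal A^SF^{(1)}\ge0$ everywhere, and the drift inequality holds on $\{F^{(0)}>m\}$. Also $\mathcal A^SF^{(1)}(q_*)>0$ at any point $q_*$ with $F^{(0)}(q_*)\le m<F^{(0)}(q_*+e_i)$ for some $i$. Fix such a point.

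Let $\Lambda=\{0,\dots,N\}^S$ contain $\{F^{(0)}\le m\}$, and let $\tau_\Lambda$ be its exit time. Put
$$u(q)=C'\,\mathbb P_q(\text{hit }q_*\text{ before }\tau_\Lambda)-\mathbb E_q\tau_\Lambda,$$
with $C'$ so large that $u\ge0$. Then $\mathcal A^Su=1$ on $\Lambda\setminus\{q_*\}$, and $\mathcal A^Su\ge0$ off $\Lambda$. So $F=C''F^{(1)}+u$ has both properties when $C''$ is large. ∎

**Verification of (P3).** During $[ns,n\theta^n]$, the process $q_S$ has generator $\mathcal A^S$. By (P2), $\mathbb E\sup_{t\le nT}\|q(t)\|\le C\sqrt n$.

Dynkin's formula for $F$ bounds the expected time in this interval with $|I(q)|\ge2$ by $Cn^{\beta/2}$. Next,
$$\mathcal A^S(v\cdot q)\ge c1_{\{|I(q)|=1\}}-C1_{\{|I(q)|\ge2\}}.$$
So the expected time with $I(q)\ne\emptyset$ is at most $C\sqrt n$.

By the definition of $Q$, the compensator of $V-QY$ is constant while $|I(q)|\le1$. Its martingale part moves only while $I(q)\ne\emptyset$. So the expected oscillation of $V-QY$ on the interval is at most $C(n^{\beta/2}+n^{1/4})=o(\sqrt n)$.

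On this interval, $q$ is the image under $\Gamma^S$ of the path with increments $d\tilde X-d(V-QY)$. The Lipschitz property gives (P3).

**Verification of (P4).** Let $Q_{ki}>0$. When queue $i$ is empty, either queue $k$ is empty or it receives extra service. So the intensity of $Y_i$ is at most $C$ times that of $Y_k+V_k$. Hence $\exp(\eta Y_i-Y_k-V_k)$ is a supermartingale for small $\eta>0$.

From any stopping time, the increment of $\eta Y_i-Y_k-V_k$ therefore exceeds $\sqrt n$ at some later time with probability at most $e^{-\sqrt n}$. Take a union bound over time $0$ and the first $n^2$ clock rings. With probability tending to one, these include all rings up to time $nT$. After scaling, this gives (11).

**Verification of (10) when $\alpha<2$.** It suffices to prove (9) for the chain $q$, since the deduction of (10) then applies unchanged.

We have $u(N)<\infty$. Indeed, with a probability that does not depend on the state, a unit of time brings $N$ arrivals to every queue and no service ring.

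Let $U$ be the killed process from $\mathbf 1$, with regulator $Y^U$. By Lemma 5.1, for a large integer $m$ the following event has probability at least $3L^{-2}$:
$$\text{for some }s<t_0,\quad U(s)>L\mathbf 1\quad\text{and}\quad X-QY^U>-(m-1)\mathbf 1\text{ on }[0,s].$$
On this event, Lemma 2.2 shows that the killed process from any $z\ge\mathbf 1$ exceeds $L\mathbf 1$ at time $s$. It also shows that each coordinate with $z_j=m$ stays above 1 on $[0,s]$.

Given initial states $q_N\ge N\mathbf 1$, truncate their coordinates at $mN$. Pass to a subsequence along which the truncated states, divided by $N$, converge. Apply Step 1 of Proposition 5.3 with $n=N^2$. With probability at least $3L^{-2}-o(1)$, the chain from the truncated state has $D_{LN}\le t_0N^2$, and no truncated coordinate empties before then. On that event, the chain from $q_N$ with the same clocks has the same increments. This proves (9).

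**Proof of Theorem C.** For critical rates, every subsequential limit is a solution, by Proposition 5.3. It is non-sticky if $\alpha<2$, by (10). Theorem A identifies it.

For general rates, each clock rate $a$ is replaced by $a^n=a(1+O(n^{-1/2}))$. On $[0,nT]$, the likelihood ratio with respect to the critical model has second moment
$$\prod_{\text{clocks}}\exp\big(nT(a^n-a)^2/a\big)=O(1).$$
Conditions (P1) and (P2) still hold, now with drift $b$. Pass to a subsequence along which both models have limits $(X,\xi)$, as in Proposition 5.3. By the Cauchy–Schwarz inequality, the new limit law is absolutely continuous with respect to the critical one on each bounded time interval.

So the new limit $Z$ is again a solution from $z$, and it is non-sticky if $\alpha<2$. Theorem A identifies it. The mode of convergence follows from (P2), as before. ∎

## 7. Jumps and the submartingale problem

### 7.1 Proof of Theorem A(3)

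Let $S$ be a minimal bad set. It is a proper subset of $\{1,\dots,d\}$, and $Q_S$ is irreducible. Consider the killed process for $R_S$, started from an interior point $y$. By (3), its lifetime $\zeta_S$ is finite. We claim that $Y(\zeta_S-)$ is finite.

Let $w>0$ be the left Perron probability vector of $Q_S$, and put $W=w\cdot Z_S$. Then
$$W=w\cdot(y+X_S)-(\rho(Q_S)-1)\,w\cdot Y.$$
This proves the claim if $\rho(Q_S)>1$.

Suppose $\rho(Q_S)=1$. Put $t_0=0$, and let $t_{k+1}$ be the first time after $t_k$ at which $\|X_S-X_S(t_k)\|=\eta W(t_k)$. For small $\eta$, (OSC) shows that a largest coordinate of $Z_S(t_k)$ stays positive on $[t_k,t_{k+1}]$. It also shows that $Y$ increases by at most $CW(t_k)$ there.

The ratios $W(t_{k+1})/W(t_k)$ are i.i.d. and nonconstant. They have mean one and lie in $[1-\eta,1+\eta]$. By Jensen's inequality and the law of large numbers, $W(t_k)$ decays exponentially. So $t_k\uparrow\zeta_S$, and $\|Y(\zeta_S-)\|\le C\sum_kW(t_k)<\infty$.

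Now start the full process with $z_S=y$ and the other coordinates large. With positive probability, those coordinates stay above 1 until $\zeta_S$, and then the process jumps. The function $z\mapsto\mathbb P_z(Z(\zeta-)\ne0)$ is harmonic in the interior, so it is positive throughout the interior. Lemma 2.3 extends this to $G$. ∎

### 7.2 Proof of Theorem B

Here $b$ is arbitrary. We recover the reflected equation from the submartingale problem by a direct local argument; see [KR] for related results.

A *band* is a compact set $\mathcal U=\{z\in\mathcal O:a\le g(z)\le a'\}$ that does not contain $0$, where $g$ is smooth and satisfies (1) strictly on $\mathcal U$. Fix $a<a_1<a_1'<a'$, and put $\mathcal U'=\{z\in\mathcal O:a_1<g(z)<a_1'\}$.

**Lemma 7.1.** *Let $R$ be arbitrary, and let $Z$ solve the submartingale problem. On the set of times $\{Z\in\mathcal U'\}$,*
$$dZ=dM+b\,dt+dK,$$
*where $M$ is a continuous local martingale with $d\langle M\rangle=\Sigma\,dt$, and $K$ is continuous and of finite variation. Moreover, $p\cdot dK\ge0$ there whenever $p\cdot Re_i\ge0$ for every face $i$ that meets $\mathcal U$.*

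*Proof.* Every smooth $f$ that satisfies (1) on $\mathcal U$ agrees on $\mathcal U'$ with a test function. To build one, take $\Theta(f+\vartheta(g))$ on $\mathcal U$, with $\Theta$ and $\vartheta$ smooth and nondecreasing. Let $\Theta$ be the identity on $f(\mathcal U)$ and constant near each of $\pm\infty$. Let $\vartheta$ vanish on $[a_1,a_1']$, and be so negative near $a$ and so positive near $a'$ that the composition is constant there. Extend by these two constants.

For every smooth $f$, the function $f+Cg$ satisfies (1) on $\mathcal U$ when $C$ is large. Taking coordinate functions for $f$ shows that $Z$ agrees with a continuous semimartingale on $\{Z\in\mathcal U'\}$. This defines $M$ and $K$. By Itô's formula,
$$\nabla f(Z)\cdot dK+\tfrac12\operatorname{tr}\big[\nabla^2f(Z)\,(d\langle M\rangle-\Sigma\,dt)\big]\ge0\tag{13}$$
on that set of times, for every smooth $f$ that satisfies (1) on $\mathcal U$.

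Fix $u\in\mathbb R^d$. Apply (13) to $Cg\pm\varepsilon\sin(u\cdot z/\varepsilon)$ and $Cg\pm\varepsilon\cos(u\cdot z/\varepsilon)$, with $C$ independent of $\varepsilon$. This bounds $|d\langle u\cdot M\rangle-u^\top\Sigma u\,dt|$ by $\varepsilon$ times a fixed locally finite measure. Hence $d\langle M\rangle=\Sigma\,dt$. The last claim is (13) with $f(z)=p\cdot z$. ∎

The lemma has the following consequence.

**(∗)** Let $w$ be a probability vector on $S$ with $w\cdot Re_i\le0$ for every face $i$ that meets $\mathcal U$. Then $Z$ never visits $\mathcal U'\cap\{z_S=0\}$.

Indeed, just after the hitting time of a compact part of this set, $w\cdot Z\ge0$ would be bounded above by the increment of a nondegenerate Brownian motion.

*Matrices with nonzero principal minors and $B\ne\{0\}$.* Take a proper minimal bad set $S$. Since $R_S$ is invertible, we can perturb the vector $w>0$ of Section 2 so that $w^\top R_S<0$. Choose $z^0$ with $I(z^0)=S$, and put
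$$\ell(z)=z_{S^c}-R_{S^cS}R_S^{-1}z_S,\qquad g(z)=-w\cdot z_S-|\ell(z)-\ell(z^0)|^2,$$
where $|\cdot|$ is the Euclidean norm. We have $\ell(Re_i)=0$ for $i\in S$. So for small $\delta$, the set $\{-\delta\le g\le1\}$ is a band around $z^0$ that meets only faces in $S$. By (∗), there is no solution from $z^0$.

*Equivalence under (M) or (V).* We show that the solutions of the submartingale problem are exactly the laws of continuous non-sticky solutions. Every such solution solves the submartingale problem, by Itô's formula applied away from the origin. Conversely, let $Z$ solve the submartingale problem.

If $B\ne\{0\}$, we are in case (M) with $\rho(Q)>1$. Let $\bar w>0$ be the left Perron vector of $Q$. Then $g=-\bar w\cdot z$ defines bands around all nonzero points. By (3) and (∗), $Z$ never visits $B\setminus\{0\}$.

For $z^0\in G$ and $S=I(z^0)$, take $g=v\cdot z_S+|z_{S^c}-z^0_{S^c}|^2$, where $v>0$ and $v^\top R_S>0$. For small $\delta$, the set $\{-1\le g\le\delta\}$ is a band that meets only faces in $S$. Cover each set $\{z:I(z)=S\}$ by countably many corresponding sets $\mathcal U'$.

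Lemma 7.1 and Farkas' lemma show that, on $\{Z\in G\}$, the direction of $dK$ lies in the cone spanned by $\{Re_i:i\in I(Z)\}$. Choose the coefficients measurably. They are bounded because $v^\top R_S>0$. This gives $dK=R\,dY$ with $Y$ as required.

Since $Z$ spends no time at $0$, the martingales $\int1_{\{\delta<\|Z\|<1/\delta\}}dM$ converge in $L^2$ as $\delta\to0$, and the limit has bracket $\Sigma t$. Adding $bt$ gives the driving Brownian motion $X$. This proves the equivalence.

*Conclusion.* Under (V) with $\alpha<2$, existence was proved in Section 5.1 and uniqueness in Proposition 4.3.

If $\alpha\ge2$, every solution reaches $0$ with positive probability, by (3). It then stays there, by Proposition 4.1, so it is not non-sticky.

Under (M) with $B\ne\{0\}$, a non-sticky solution enters $G$. It then jumps with positive probability, by Theorem A(3), so it is not continuous. ∎

## 8. Proof of Corollary D

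All extra rates with $A\ne\emptyset$ are positive. Put $\gamma_i=p_i/(1-p_i)$, so that $Q_{ji}=\lambda_j\gamma_i/\lambda_i$. In the coordinates $x_i=z_i/\lambda_i$, the direction of reflection on face $i$ is $e_i-\gamma_i\sum_{j\ne i}e_j$.

For $i\in S$, the number $\gamma_i\sum_{j\in S\setminus\{i\}}p_j-p_i$ has the sign of $\sum_{j\in S}p_j-1$. By the Perron–Frobenius theorem, so does $\rho(Q_S)-1$. This identifies the bad sets. Since $\bar p\ge\sum_i\phi_i=1$, condition (M) holds.

(1) Let
$$f=\Big(\sum_ip_ix_i\Big)^2-(\bar p-1)\sum_ip_ix_i^2.$$
On face $i$, its derivative in the direction of reflection is $2\big(p_i-\gamma_i(1-p_i)\big)\sum_jp_jx_j=0$. Also,
$$\mathcal Lf=2\sum_ip_i(1-\bar p+p_i)/\lambda_i=:a>0.$$
The support of a point of $B$ has $p$-mass at most $\bar p-1$. So $f\le0$ on $B$, by the Cauchy–Schwarz inequality. At $z=\lambda$ we have $f=\bar p$. Optional stopping, using the left limit at $\zeta$, gives
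$$\bar p+a\,\mathbb E_\lambda[T_r\wedge\zeta]\le Cr^2\,\mathbb P_\lambda(T_r<\infty)\asymp r^{2-\alpha},$$
where the last estimate follows from (2) and Harnack's inequality.

This excludes $\alpha>2$. If $\alpha=2$, it gives $\mathbb E_\lambda\zeta<\infty$. But (7), summed over large $k$, then gives
$$\mathbb E_\lambda\zeta\ge c\sum_k4^k\,\mathbb P_\lambda(T_{2^{k+1}}<\infty)=\infty.$$
Hence $\alpha<2$. When $B=\{0\}$, we have $\bar p-p_i<1$ for all $i$, so $a>0$ automatically.

(2) Let $f=\sum_{i<j}x_ix_j\ge0$. Then $\mathcal Lf=0$. On face $i$, its derivative in the direction of reflection is $(1-(d-2)\gamma_i)\sum_jx_j\le0$. So $f(Z)$ is a supermartingale for the killed process. By (5) and scaling,
$$C\ge\mathbb E_{\mathbf 1}\big[f(Z(T_r));\,T_r<\infty\big]\ge c\,r^2\pi(r).$$
Hence $\alpha\ge2$. ∎
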